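\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Cl}{{\mathcal C}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\numberwithin{equation}{section}

\title{A natural boundary for supercritical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kunz--Souillard \cite{KS} proved that the free energy of supercritical percolation is singular at zero field, and droplet theory treats this singularity as the end point of a cut. We show that in every dimension $d\geq2$ the free energy continues past the imaginary axis up to a smooth curve and that, for all $p>p_c$ outside a set of Hausdorff dimension zero, this curve is a natural boundary.
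\end{abstract}

\maketitle

\section{Introduction}

A classical question about first order phase transitions is whether the free energy of a stable phase can be continued analytically to describe a metastable one. The traditional answer can be seen in a model sum over droplets of area $n$ and perimeter $\sqrt n$,
\begin{equation}
\label{eq:toy}
\sum_{n\geq1}e^{-\sqrt n}e^{-hn},\qquad \Re h\geq0 .
\end{equation}
Its Taylor series at $h=0$ diverges, so there is no continuation \emph{through} the origin. There is, however, a continuation \emph{around} it. By the Abel--Plana formula, \eqref{eq:toy} differs from $\int_0^\infty e^{-\sqrt x-hx}dx$ by a function holomorphic near $0$, and by rotating the contour we can reach the negative axis from either side. The two values differ by a term of exponential order $e^{-1/(4|h|)}$. Such a cut is the basis of Langer's theory of metastability \cite{La} -- see also Fisher \cite{Fi} and, for theorems about sums like \eqref{eq:toy}, Penrose \cite{Pe}. For lattice spin systems at low temperature, Isakov \cite{Is} and Friedli--Pfister \cite{FP} excluded continuation through the transition point. Their theorems leave room for a continuation around it.

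In percolation the sum over droplets is an exact formula. Consider Bernoulli bond percolation on $\ZZ^d$, $d\geq2$. Let $\Cl$ be the cluster of the origin, $|\Cl|$ its number of vertices, and $\theta(p):=\PP_p(|\Cl|=\infty)$. The \emph{free energy} in the (ghost) field $h$ is
\begin{equation}
\label{eq:f}
f(p,h):=\sum_{n\geq1}\frac{\PP_p(|\Cl|=n)}{n}\,e^{-hn},\qquad \Re h\geq0 .
\end{equation}
For $p_c<p<1$ the coefficients decay like $\exp(-cn^{(d-1)/d})$ \cite{ADS,KZ,GM}, with the constant given by the Wulff construction \cite{ACC,Ce}. Kunz--Souillard \cite{KS} showed that $f$ is singular at $h=0$ in this range and that, for $p$ close to $1$, it is smooth and Borel summable there. Lubensky--McKane \cite{LM} then carried Langer's method over to percolation, obtaining predictions for cluster numbers from a discontinuity across the negative axis. More recently, Georgakopoulos--Panagiotis \cite{GP} proved that $\theta$ and $f(\cdot,0)$ are analytic functions of $p>p_c$.

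Here we decide whether the cut exists, for all supercritical $p$ outside a very small set. The free energy does continue beyond the half plane where \eqref{eq:f} converges, but only up to a curve tangent to the imaginary axis. Recall that polar sets (sets of logarithmic capacity zero) have Hausdorff dimension zero, and that a countable union of compact polar sets is polar.

\medskip
\noindent{\bf Theorem.} {\em Let $d\geq2$. For every $p\in(p_c,1)$ there exist $\epsilon>0$ and a real valued $\varphi\in C^\infty((-\epsilon,\epsilon))$,
\begin{equation}
\label{eq:phi}
\varphi(y)=\frac{\sigma^2(p)}{2\theta(p)}\,y^2+O(|y|^3),\qquad \sigma^2(p)\geq\frac{p(1-p)}{d}\,\theta'(p)^2>0,
\end{equation}
such that $f(p,\cdot)$ continues holomorphically to
\[
\mathcal D_p:=\{x+iy\,:\,|y|<\epsilon,\ x>-\varphi(y)\},
\]
and $|\partial_h^kf|\leq C^{k+1}(k!)^{d/(d-1)}$ in $\mathcal D_p$ for all $k$.

There is a polar set $\mathcal E$ such that for $p\in(p_c,1)\setminus\mathcal E$ this continuation cannot be extended across any point of the curve $x=-\varphi(y)$, $|y|<\epsilon$. In particular, for these $p$ the free energy does not continue to $\{0<|h|<\delta,\ |\arg h|<\frac\pi2+\delta\}$ for any $\delta>0$.}

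\medskip
\noindent{\bf Remarks.} 1. We know of no earlier theorem, for any $p\in(p_c,1)$, about the continuation of $f$ into $\Re h<0$. The result does not contradict the asymptotic predictions of \cite{LM}. It shows that on the lattice they cannot come from an actual cut at $0$.

\noindent
2. For $p\notin\mathcal E$ the function $f(p,\cdot)$ satisfies no algebraic differential equation. Indeed, take a polynomial equation $R(h,f,\dots,f^{(k)})=0$ of least order and then of least degree in $f^{(k)}$. Evaluated on $f$, the derivative of $R$ in its last argument is holomorphic in $\mathcal D_p$, continuous up to the curve, and not identically zero. It is therefore nonzero at some point of the curve. Near that point we can solve for $f^{(k)}$, and Cauchy's theorem for ordinary differential equations continues $f$ across the curve.

\noindent
3. We do not know if $\mathcal E$ is empty, and the proof does not identify a specific $p$ outside $\mathcal E$. The theorem is also local: it says nothing about paths which go around the ends of the curve.

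\noindent
4. The first part combines block renormalization \cite{Pi}, used with complex $p$ in \cite{GP}, with Zahradn\'{\i}k's version of Pirogov--Sinai theory \cite{Za}, developed for complex parameters in \cite{BI,BBCK}. The second part rests on the fact that holomorphic extendability propagates along complex curves in a hypersurface (see Hanges--Treves \cite{HT}; we need only a lemma of Hartogs type). This takes us to $p=1$, where we use a capacity argument in the spirit of P\'olya \cite{Po}. The role of cubes in the top coefficients of low temperature series was exploited by Luo--Tian \cite{LT,LT2}, who proved differential transcendence of the Ising free energy in a field as a function of the coupling.

\medskip
In \S\ref{s:poly} we express $f$ through a polymer gas with weights holomorphic in $(p,h)$. In \S\ref{s:cont} we construct the pressure $\psi$ of this gas and continue $f$ to the set $\Re\psi<0$. The hypersurface $\Re\psi=0$ is foliated by complex curves which reach $p=1$, and in \S\ref{s:nat} we use them to produce the natural boundary. The appendix makes a known renormalization estimate uniform in $p$.

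\section{Reduction to a polymer gas}
\label{s:poly}

We fix $p_1\in(p_c,1)$ and put $J:=[p_1,1]$ and $r:=10d+2$. The aim of this section is to rewrite $f$, for $p\in J$, using weights which are exponentially small in the surface of a droplet.

Given $N$, we associate to $b\in\ZZ^d$ the set of vertices $Q_b:=Nb+\{0,\dots,N-1\}^d$. We call $b$ a \emph{block} and write $Q_X:=\bigcup_{b\in X}Q_b$. Distances and diameters are taken in $\ell^\infty$, and two blocks are adjacent if their distance is one. We write $X^{(k)}$ for the set of blocks within distance $k$ of $X$, and $\partial X:=X^{(1)}\setminus X$. Minima of sets of blocks or vertices refer to the lexicographic order. There are at most $C^n$ connected sets of $n$ blocks containing $0$, with $C=C(d)$.

Let $X$ be a finite connected set of blocks. Its complement has one infinite component, the \emph{exterior}. The other components are the \emph{holes}, and the \emph{hull} $\widehat X$ is the union of $X$ and its holes. For each component $H$ of the complement, $H\cap\partial X$ is connected \cite{Ti}. The complement of a hole is connected and infinite, so a hole contains the hull of each of its connected subsets. If $U$ is a union of holes of $X$, every coordinate line meeting $U$ meets $X$. Using also the Loomis--Whitney inequality, we get
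\begin{equation}
\label{eq:holes}
\partial U\subset X,\qquad |U|\leq|X|\diam X,\qquad |U|\leq|X|^{d/(d-1)} .
\end{equation}

A \emph{polymer} is a pair $\Gamma=(X,U)$, where the \emph{support} $X$ is finite, connected and nonempty, and $U$ is a (possibly empty) union of holes of $X$. Its \emph{body} is $X\cup U$. For two polymers with disjoint supports,
\begin{equation}
\label{eq:nest}
\text{the bodies are disjoint, \ or \ $\widehat{X'}\subset U$, \ or \ $\widehat X\subset U'$.}
\end{equation}
Indeed, each support lies in one component of the complement of the other. If $X'\cap U=X\cap U'=\emptyset$, two intersecting holes in $U$ and $U'$ would coincide, and their boundary would lie in $X\cap X'$.

Given weights $\rho(\Gamma)$ and a finite set of blocks $V$, we put
\begin{equation}
\label{eq:Z}
Z(V):=\sum_{\{\Gamma_i\}}\prod_i\rho(\Gamma_i),
\end{equation}
summing over families of polymers with pairwise disjoint bodies contained in $V$.

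\begin{prop}
\label{p:poly}
For every $\tau>0$ there exist $N$, $\delta>0$, an open set $\mathcal U\subset\CC$ containing $J$, and entire functions $f_0$, $\rho(X,U)$, $\rho_\gamma(X,V)$ of $(p,h)$ with the following properties. Here $(X,U)$ and $(X,V)$ are polymers and $\gamma$ is a connected set with $0\in\gamma\subset X$.
\begin{enumerate}
\item[(a)] On $\mathcal B:=\mathcal U\times\{|h|<\delta\}$,
\[
\sum_U|\rho(X,U)|\leq e^{-\tau|X|},\qquad \sum_{\gamma,V}|\rho_\gamma(X,V)|\leq e^{-\tau|X|}.
\]
\item[(b)] $\rho$ is translation invariant and vanishes if $|X|=1$. At $h=0$ we have $\sum_U\rho(X,U)=0$.
\item[(c)] For each cube of blocks $\Lambda$ there is a random variable $Y_\Lambda\geq0$, determined by the edges in $Q_{\Lambda^{(r)}}$, such that $Z(\Lambda^{(r)})=\EE_pe^{-hY_\Lambda}$ for $p\in J$. Moreover, $\EE_pY_\Lambda/|Q_\Lambda|\to\theta(p)$ as $|\Lambda|\to\infty$, and $Y_\Lambda=|Q_\Lambda|$ almost surely if $p=1$.
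\item[(d)] For $p\in J$ and $\Re h\geq0$, with finite inner sums,
\[
f=f_0+\sum_{\gamma}\sum_{X,V}\rho_\gamma(X,V)Z(V).
\]
\end{enumerate}
\end{prop}

\subsection{Good blocks and shadows}

A cluster, and each of its vertices, is \emph{long} if its diameter exceeds $10dN$. Let $L$ be the set of long vertices. A block $b$ is \emph{good} if every block of $\{b\}^{(1)}$ contains a long vertex, and any two long vertices in these blocks are joined by an open path in $Q_{\{b\}^{(r)}}$. Otherwise $b$ is \emph{bad}, and $\beta_b$ denotes the indicator of that event. It is determined by the edges in $Q_{\{b\}^{(r)}}$. The following is proved in the appendix.

\begin{lemm}
\label{l:good}
If $p'>p_c$ then $\sup_{p\in[p',1]}\EE_p\beta_0\to0$ as $N\to\infty$.
\end{lemm}

Any finite set $D$ of blocks contains at least $|D|/(4r+1)^d$ blocks with disjoint $r$-neighbourhoods. Hence, if $\EE_p\beta_0\leq\eta\leq\frac12$,
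\begin{equation}
\label{eq:peierls}
\EE_p\prod_{b\in D}(\beta_b+\eta)\leq2^{|D|}(2\eta)^{|D|/(4r+1)^d}.
\end{equation}
For $\eta$ small, depending only on $d$, counting connected sets then gives
\begin{equation}
\label{eq:tail}
\PP_p(\text{$0$ is in the hull of a connected set of exactly $k$ bad blocks})\leq e^{-k}.
\end{equation}
In particular the \emph{bad components}, that is the components of the set of bad blocks, are almost surely finite.

For \emph{any} finite connected set of blocks $\gamma$ we define a graph $\mathcal G_\gamma$. Its nodes are the vertices in $L\cap Q_\gamma$ and the components $H$ of $\ZZ^d\setminus\gamma$. Two vertices are joined if they span an open edge, and a vertex is joined to $H$ if an open edge leads from it to $Q_H$. This graph is determined by the edges in $Q_{\gamma^{(r)}}$. The \emph{shadow} $S_\gamma\subset Q_{\widehat\gamma}$ consists of the vertices in $L\cap Q_\gamma$, and of the sets $Q_H$, which are not connected to the exterior in $\mathcal G_\gamma$. For finite sets $T,\Lambda$ of blocks we put
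\[
S_T:=\bigcup_{\gamma\text{ a component of }T}S_\gamma,\qquad
Y_\Lambda:=\big|L\cap Q_\Lambda\setminus S_{\{b\in\Lambda\,:\,b\text{ is bad}\}}\big| .
\]
Let $\mathcal A$ be the event that $\Cl$ is finite and long and $\min\Cl=0$.

\begin{lemm}
\label{l:shadow}
Let $\gamma$ be a finite bad component.
\begin{enumerate}
\item[(i)] The cluster of a long vertex in $S_\gamma$ is contained in $Q_{\widehat\gamma}$.
\item[(ii)] The least vertex of a finite long cluster lies in a bad block. If this block belongs to $\gamma$, the cluster is contained in $S_\gamma$.
\item[(iii)] Suppose $0\in\gamma$. Then $\mathcal A$ holds if and only if $0\in L$, the component $A$ of $0$ in $\mathcal G_\gamma$ does not contain the exterior, and $\min(A\cap Q_\gamma)=0$. In that case, if $W$ is the union of the holes belonging to $A$,
\begin{equation}
\label{eq:size}
|\Cl|=|A\cap Q_\gamma|+|L\cap Q_{W\cap\partial\gamma}|+Y_{W\setminus\partial\gamma}.
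\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
Let $H$ be a component of $\ZZ^d\setminus\gamma$. Since $H\cap\partial\gamma$ is a connected set of good blocks, all long vertices in the blocks of $(H\cap\partial\gamma)^{(1)}$ belong to a single cluster $\Cl_H$, and $\Cl_H$ meets each of these blocks. A long cluster meets both $Q_H$ and its complement if and only if it is $\Cl_H$. Let the node $H$ represent $\Cl_H$, and let a vertex represent its own cluster. Cutting an open path into edges in $Q_\gamma$ and excursions into the sets $Q_H$, we see that two nodes are connected in $\mathcal G_\gamma$ exactly when they represent the same cluster. We write $\Cl_{\rm ext}$ for the cluster represented by the exterior.

A long vertex in $S_\gamma$ does not belong to $\Cl_{\rm ext}$, so its cluster cannot leave $Q_{\widehat\gamma}$. This is (i).

For (ii), let $\Cl'$ be a finite long cluster with $\min\Cl'\in Q_b$. If $b$ were good, $\Cl'$ would meet $Q_{b-e_1}$, which is impossible. Suppose $b\in\gamma$. Since $\Cl_{\rm ext}$ meets $Q_{\min\gamma-e_1}$, we have $\Cl'\neq\Cl_{\rm ext}$. As $\Cl'$ meets $Q_\gamma$, it equals $\Cl_H$ whenever it meets $Q_H$. Thus $\Cl'\subset S_\gamma$.

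In (iii) the conditions are necessary by (ii). If they hold then $\Cl\neq\Cl_{\rm ext}$, so $\Cl\subset Q_{\widehat\gamma}$ is finite, and $\Cl\cap Q_\gamma=A\cap Q_\gamma$. If $\Cl$ meets $Q_H$ for a hole $H$, then $\Cl=\Cl_H$ meets $Q_{\min H-e_1}$, and so $\min\Cl\notin Q_H$. Hence $\min\Cl=0$.

The holes met by $\Cl$ are those in $W$. Let $H$ be one of them. A long vertex in $Q_H$ lies outside $\Cl$ exactly when its cluster is contained in $Q_H$. By (i) and (ii) this happens exactly when the vertex is in the shadow of a bad component contained in $H$. The hulls of these components avoid $\partial\gamma$, and \eqref{eq:size} follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:poly}}

For disjoint finite sets of blocks $T,M$ put $n_b:=|L\cap Q_b\setminus S_T|$ and
\[
w(T,M):=\prod_{b\in T}\beta_be^{-hn_b}\prod_{b\in M}\big((1-\beta_b)e^{-hn_b}-1\big).
\]
Summing over the possible sets $T$ of bad blocks in a finite set $\Lambda$, and expanding the product over $\Lambda\setminus T$, we obtain
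\begin{equation}
\label{eq:expand}
e^{-hY_\Lambda}=\sum_{T,M\subset\Lambda,\ T\cap M=\emptyset}w(T,M).
\end{equation}
Link two blocks of $T\cup M$ when their $r$-neighbourhoods intersect. This splits $(T,M)$ into \emph{classes} $(T_i,M_i)$, and the sets $X_i:=(T_i\cup M_i)^{(r)}$ are connected and pairwise disjoint. For a hole $H$ of $X_i$, the set $Q_H$ is either contained in $S_{T_i}$ or disjoint from it. Let $U_i$ be the union of the holes of the first kind. Both $w(T_i,M_i)$ and $U_i$ are determined by the edges in $Q_{X_i}$. We define
\[
\rho(X,U):=\sum\EE_p\big[w(T_1,M_1)\,\mathbf 1_{U_1=U}\big],
\]
summing over pairs $(T_1,M_1)$ which form one class and have $X_1=X$. This is a polynomial in $p$ and $e^{-h}$. At $h=0$ we have $w(T,M)=(-1)^{|M|}\prod_{b\in T\cup M}\beta_b$, and summing over the splittings of a fixed nonempty $T\cup M$ gives zero. This proves (b).

\smallskip\noindent\emph{Proof of} (c). Fix a configuration and call a class $i$ \emph{hidden} if $X_i\subset U_j$ for some $j$. We claim that the terms of \eqref{eq:expand} with a hidden class cancel. Take the least block of $T\cup M$ which belongs to a hidden class, say $i$, and move it from $T$ to $M$ or from $M$ to $T$. The sets $X_k$ do not change. Since $\widehat X_i\subset U_j$, neither $S_T$ nor the set of hidden classes changes. As $n_b=0$ on $X_i$, the factor of the block we moved changes between $\beta_b$ and $-\beta_b$. We have thus found a sign reversing involution.

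By \eqref{eq:nest}, no class is hidden exactly when the bodies $X_i\cup U_i$ are disjoint. In that case $S_{T_j}$ avoids $Q_{X_i}$ for $j\neq i$, so $w(T,M)=\prod_iw(T_i,M_i)$. Taking expectations and using independence gives $\EE_pe^{-hY_\Lambda}=Z(\Lambda^{(r)})$ for cubes.

By Lemma \ref{l:shadow}, (i) and (ii), a vertex is almost surely in an infinite cluster if and only if it is long and in the shadow of no bad component. So $Y_\Lambda$ counts $x\in Q_b$, $b\in\Lambda$, exactly when $x$ is in an infinite cluster, unless $b$ lies in the hull of a bad component not contained in $\Lambda$. We choose $N$ below so that \eqref{eq:tail} holds on $J$. The exception then has probability $O(e^{-\dist(b,\Lambda^c)})$, and $\EE_pY_\Lambda/|Q_\Lambda|\to\theta(p)$. For $p=1$ all vertices are long and all blocks are good.

\smallskip\noindent\emph{Proof of} (d). By translation invariance, $f=\EE_p[e^{-h|\Cl|};\,|\Cl|<\infty,\ \min\Cl=0]$. There are finitely many possibilities for a cluster $\Cl$ which is not long, and we call their contribution $f_0$. On $\mathcal A$ the block $0$ is bad, and Lemma \ref{l:shadow} gives
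\[
f=f_0+\sum_{\gamma\ni0}\sum_W\EE_p\big[\Theta_{\gamma,W}\,e^{-hY_{W\setminus\partial\gamma}}\big].
\]
Here $\Theta_{\gamma,W}$ is $\exp(-h|A\cap Q_\gamma|-h|L\cap Q_{W\cap\partial\gamma}|)$ times the indicator of the event that $\gamma$ is a bad component, the conditions in (iii) hold, and the holes belonging to $A$ have union $W$. It is determined by the edges in $Q_B$, $B:=\gamma^{(r+1)}$.

Apply \eqref{eq:expand} with $\Lambda=W\setminus\partial\gamma$, and merge the classes with $X_i\cap B\neq\emptyset$ into a root class $(T_0,M_0)$, which may be empty. Put $X_0:=B\cup(T_0\cup M_0)^{(r)}$ and define $U_0$ from $S_{T_0}$ as before. Every other class has $\widehat X_i\subset W$, so the root class is not hidden. The cancellation above, which uses only the other classes, leaves the families with disjoint bodies in $W\setminus(X_0\cup U_0)$. That set is a union of holes of $X_0$. Hence (d) holds with
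\[
\rho_\gamma(X,V):=\sum_W\ \sum_{(T_0,M_0):\,X_0=X}\EE_p\big[\Theta_{\gamma,W}\,w(T_0,M_0)\,\mathbf 1_{W\setminus(X_0\cup U_0)=V}\big].
\]

\smallskip\noindent\emph{Proof of} (a). Let $\eta>0$ be small and fix $p'\in(p_c,p_1)$. By Lemma \ref{l:good} we can choose $N$ with $\EE_p\beta_0\leq\eta$ on $[p',1]$. If $G$ depends on $m$ edges, the polynomial $p\mapsto\EE_pG$ satisfies
\[
|\EE_pG|\leq(|p|+|1-p|)^m\,\EE_{\tilde p}|G|,\qquad \tilde p:=\frac{|p|}{|p|+|1-p|},\quad p\in\CC .
\]
We take a bounded neighbourhood $\mathcal U$ of $J$ on which $\tilde p\geq p'$ and $(|p|+|1-p|)^{dN^d}\leq2$, and put $\delta:=\eta N^{-d}$. For $|h|<\delta$ each factor of $w$ is bounded by $2(\beta_b+\eta)$, and $\sum_W|\Theta_{\gamma,W}|\leq2^{|X|}\prod_{b\in\gamma}\beta_b$. The sums over $U$, or over $W$ and $V$, run over disjoint events. There are at most $4^{|X|}$ choices of $(T_1,M_1)$, or of $(\gamma,T_0,M_0)$, and the union $D$ of these sets satisfies $D\subset X\subset D^{(r+1)}$. By \eqref{eq:peierls} both sums in (a) are at most $C^{|X|}(2\eta)^{c|X|}$, where $C,c>0$ depend only on $d$. It remains to take $\eta$ small. \qed

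\section{Holomorphic continuation}
\label{s:cont}

The first part of the theorem will follow from Proposition \ref{p:poly} and the next result. We write $\xi=(p,h)$.

\begin{prop}
\label{p:psi}
If $\tau$ is large enough, depending only on $d$, there is $\psi\in C^\infty(\mathcal B;\CC)$ such that $\psi(p,0)=0$ and, for every finite $V$,
\begin{equation}
\label{eq:Zbound}
|Z(V)|\leq\exp\big(|\partial V|+|V|\max(\Re\psi,0)\big)\quad\text{on }\mathcal B .
\end{equation}
At each point where $\Re\psi\geq0$, the Taylor series of $\psi$ contains only holomorphic monomials, $Z(V)\neq0$, and along cubes with $|V|\to\infty$,
\begin{equation}
\label{eq:limit}
|V|^{-1}\log|Z(V)|\to\Re\psi,\qquad |V|^{-1}\partial_\xi^\alpha\log Z(V)\to\partial_\xi^\alpha\psi,\quad|\alpha|\geq1 .
\end{equation}
\end{prop}

We use the theorem of Koteck\'y--Preiss \cite{KP} in the following form. Given $\epsilon_0>0$, let $\tau$ be large and let $K$ be translation invariant weights with
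\begin{equation}
\label{eq:K}
\sum_U|K(X,U)|\leq e^{-(\tau-3)|X|}.
\end{equation}
Let $\Xi(V)$ be the sum of $\prod_iK(\Gamma_i)$ over families with pairwise disjoint \emph{supports} and with bodies contained in $V$. Then $\Xi(V)\neq0$, and the branch of its logarithm which vanishes at $K=0$ is $\sum\Phi(\mathcal X)$. The sum is over sets $\mathcal X$ of polymers with bodies in $V$ which cannot be split into two parts with disjoint supports. The term $\Phi(\mathcal X)$ is translation invariant, is a holomorphic function of the weights of the polymers in $\mathcal X$ alone, and
\begin{equation}
\label{eq:KP}
\sum_{\mathcal X:\ 0\in\bigcup_{\mathcal X}X}|\Phi(\mathcal X)|e^{\|\mathcal X\|}\leq\epsilon_0,\qquad\|\mathcal X\|:=\sum_{(X,U)\in\mathcal X}|X| .
\end{equation}
(In the notation of \cite{KP}, take $a=\epsilon_0|X|$ and $d=|X|$.) There is $C_d$ such that
\[
\sum_{b\in V}e^{-\dist(b,V^c)/2}\leq C_d|\partial V|
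\]
for all finite $V$, and we fix $\epsilon_0:=\min(\frac14,\frac1{2C_d})$.

\subsection{Truncated gases}

Let $Z_R(V)$ be the part of \eqref{eq:Z} in which all supports have diameter at most $R$. Thus $Z_0=1$.

\begin{lemm}
\label{l:trunc}
Put $\Omega_0:=\mathcal B$, $\psi_0:=0$ and $s_0:=0$. For $R\geq1$ there are holomorphic functions $\psi_R$ and $s_R(V)$ on
\[
\Omega_R:=\{\xi\in\Omega_{R-1}\,:\,\Re\psi_{R-1}(\xi)>-2/R\}
\]
such that $Z_R(V)=\exp(\psi_R|V|+s_R(V))$ and
\begin{equation}
\label{eq:incr}
|\psi_R-\psi_{R-1}|\leq\epsilon_0e^{-R},\qquad|s_R(V)-s_{R-1}(V)|\leq\tfrac12e^{-R/2}|\partial V| .
\end{equation}
In particular $|s_R(V)|\leq|\partial V|$. For all $p\in\mathcal U$ we have $(p,0)\in\Omega_R$ and $\psi_R(p,0)=0$.
\end{lemm}

\begin{proof}
We put $K(X,U):=\rho(X,U)/Z(U)$, and let $\Xi_R$ be the partition function $\Xi$ with the weights of supports of diameter greater than $R$ replaced by zero. We prove by induction the statement of the lemma and also that, on $\Omega_R$, \eqref{eq:K} holds for $\diam X\leq R$ and $Z_R=\Xi_R$.

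If $\diam X=R$ then $\diam U<R$, so $Z(U)=Z_{R-1}(U)$. By \eqref{eq:holes},
\[
|Z(U)|\geq\exp(-2|U|/R-|\partial U|)\geq e^{-3|X|}\quad\text{on }\Omega_R,
\]
which gives \eqref{eq:K}. In a family contributing to $\Xi_R(V)$, select the polymers whose supports are not contained in the set $U$ of another member. By \eqref{eq:nest} their bodies are disjoint, and every other member has its body in the set $U$ of one of them. Summing over the other members produces a factor $\Xi_{R-1}(U)=Z(U)$ for each selected polymer. Hence $\Xi_R(V)=Z_R(V)$.

Let $\psi_R$ be the sum of $\Phi(\mathcal X)$ over the sets $\mathcal X$ whose supports have diameters at most $R$ and have least block $0$. Put $s_R(V):=\log\Xi_R(V)-\psi_R|V|$. Then $-s_R(V)$ is the sum of $\Phi(\mathcal X)$ over those sets, with the same bound on diameters, which have least block $b\in V$ and some body not contained in $V$. Such a set has $\|\mathcal X\|\geq\dist(b,V^c)$. A set which is counted at level $R$ but not at level $R-1$ has $\|\mathcal X\|\geq R$. Now \eqref{eq:incr} follows from \eqref{eq:KP} and the choice of $\epsilon_0$.

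Finally let $h=0$, and assume inductively that $(p,0)\in\Omega_R$ and $K=\rho$ there for $\diam X\leq R$. Let $V$ be a cube or a union of holes of a connected set. It contains the hull of each of its connected subsets, so the sums over $U$ in $\Xi_R(V)$ are unrestricted. Proposition \ref{p:poly}(b) then gives $\Xi_R(V)=1$. The same holds for the weights $tK$, $0\leq t\leq1$, so $\log\Xi_R(V)=0$. Large cubes give $\psi_R(p,0)=0$, whence $(p,0)\in\Omega_{R+1}$. Unions of holes give $Z(U)=1$, that is $K=\rho$, for $\diam X=R+1$.
\end{proof}

When the induction stops, the full partition function is still controlled by the boundary.

\begin{lemm}
\label{l:unstable}
If $\xi\in\Omega_{R-1}$ and $\Re\psi_{R-1}(\xi)<-1/R$, then $|Z(V)|\leq e^{|\partial V|}$ at $\xi$ for every finite $V$.
\end{lemm}

\begin{proof}
Call a polymer \emph{large} if $\diam X\geq R$. In \eqref{eq:Z} fix the large polymers $\Gamma_i$, and let $V'$ be $V$ with their bodies removed. The sum over the remaining polymers is $Z_{R-1}(V')$, and $\partial V'\subset\partial V\cup\bigcup_iX_i$. By Lemma \ref{l:trunc},
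\[
|Z(V)|\leq e^{|\partial V|}I(V),\qquad I(V):=\sum_{\{\Gamma_i\}\text{ large}}e^{-|V'|/R}\prod_i|\rho(\Gamma_i)|e^{|X_i|}.
\]
We show that $I(V)\leq1$ by induction on $|V|$, starting from $I(\emptyset)=1$. The block $b=\min V$ is either in $V'$ or is the least block of one of the supports. The induction hypothesis therefore gives, for $\tau$ large,
\[
I(V)\leq e^{-1/R}+\sum_{\min X=b,\ |X|>R}e^{-(\tau-1)|X|}\leq e^{-1/R}+\tfrac12e^{-R}\leq1 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{p:psi}}

Put $F_0:=\mathcal B$ and
\[
F_R:=\{\xi\in F_{R-1}\,:\,\Re\psi_{R-1}(\xi)\geq-\tfrac3{2R}\}.
\]
By induction $F_R$ is closed in $\mathcal B$ and contained in $\Omega_R$. With $a:=\dist(\xi,\partial\mathcal B)$ in the Euclidean norm, we claim that
\begin{equation}
\label{eq:ball}
\xi\in F_R\ \Longrightarrow\ B(\xi,a/R)\subset\Omega_R .
\end{equation}
This is clear for $R=1$. Suppose it holds up to $R-1$, and let $\xi\in F_R$, $|\xi'-\xi|<a/R$. The Schwarz lemma, applied to $\psi_j-\psi_{j-1}$ on $B(\xi,a/j)$, gives
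\[
|\psi_{R-1}(\xi')-\psi_{R-1}(\xi)|\leq\sum_{j<R}2\epsilon_0e^{-j}\frac jR<\frac1{2R},
\]
so $\xi'\in\Omega_R$. From \eqref{eq:incr}, \eqref{eq:ball} and Cauchy estimates we get, on $F_R$ and locally uniformly in $\mathcal B$,
\begin{equation}
\label{eq:cauchy}
\begin{gathered}
|\partial^\alpha(\psi_R-\psi_{R-1})|\leq C_\alpha R^{|\alpha|}e^{-R},\\
|\partial^\alpha(s_R(V)-s_{R-1}(V))|\leq C_\alpha R^{|\alpha|}e^{-R/2}|\partial V| .
\end{gathered}
\end{equation}

Choose $\chi\in C^\infty(\RR;[0,1])$ which vanishes on $(-\infty,-\frac32]$ and equals $1$ exactly on $[-1,\infty)$. Let $\chi_0:=1$, and let $\chi_R:=\chi_{R-1}\,\chi(R\Re\psi_{R-1})$, extended by zero outside $\Omega_{R-1}$. Then $\chi_R$ is smooth and supported in $F_R$. By \eqref{eq:cauchy}, its derivatives of order $m$ are locally $O(R^{2m})$. Hence
\[
\psi:=\sum_{R\geq1}\chi_R\,(\psi_R-\psi_{R-1})
\]
converges in $C^\infty(\mathcal B)$, and $\psi(p,0)=0$ by Lemma \ref{l:trunc}. There are two cases.

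Suppose $\chi_R(\xi)<1$ for some $R$, and take the first such $R$. Then $\xi\in\Omega_{R-1}$, $\Re\psi_{R-1}(\xi)<-1/R$, and $|\psi(\xi)-\psi_{R-1}(\xi)|\leq2\epsilon_0e^{-R}<1/R$. So $\Re\psi(\xi)<0$, and \eqref{eq:Zbound} is Lemma \ref{l:unstable}.

Suppose instead that $\chi_R(\xi)=1$ for all $R$. Then $\Re\psi_{R-1}(\xi)\geq-1/R$, and all derivatives of $\chi_R$ vanish at $\xi$. Thus $\Re\psi(\xi)\geq0$, and every derivative of $\psi$ at $\xi$ is the limit of the same derivative of the holomorphic functions $\psi_R$. Since $Z(V)=Z_R(V)$ for $R\geq\diam V$, letting $R\to\infty$ in Lemma \ref{l:trunc} and using \eqref{eq:cauchy} gives \eqref{eq:Zbound} and \eqref{eq:limit}. \qed

\subsection{Proof of the first part of the theorem}
\label{s:first}

If $(X,V)$ is a polymer and $\Re\psi\leq0$, then $|Z(V)|\leq e^{|X|}$ by \eqref{eq:holes} and \eqref{eq:Zbound}. For $\tau$ large, Proposition \ref{p:poly}(a) shows that
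\begin{equation}
\label{eq:F}
F:=f_0+\sum_{X\ni0}G_X,\qquad G_X:=\sum_{\gamma,V}\rho_\gamma(X,V)Z(V),
\end{equation}
converges absolutely and uniformly on $\{\Re\psi\leq0\}$. So $F$ is bounded there and holomorphic on $\{\Re\psi<0\}$. If $p\in J$ and $\Re h\geq0$, then $|Z(V)|\leq1$ for large cubes by Proposition \ref{p:poly}(c), and \eqref{eq:limit} forces $\Re\psi\leq0$. Proposition \ref{p:poly}(d) now gives
\begin{equation}
\label{eq:Ff}
F(p,h)=f(p,h),\qquad p\in J,\quad\Re h\geq0,\quad|h|<\delta .
\end{equation}

Next we apply \eqref{eq:limit} at $h=0$. For $p\in J$, Proposition \ref{p:poly}(c) gives
\begin{equation}
\label{eq:taylor}
N^{-d}\psi(p,h)=-\theta(p)h+\tfrac12\sigma^2(p)h^2+O(|h|^3),\qquad\sigma^2(p):=\lim_{|\Lambda|\to\infty}\frac{\Var_pY_\Lambda}{|Q_\Lambda|}.
\end{equation}
In particular $\theta$ is smooth on $J$, and the mixed derivative in \eqref{eq:limit} shows that $\partial_p\EE_pY_\Lambda/|Q_\Lambda|\to\theta'(p)$. Let $p\in(p_1,1)$. Since $Y_\Lambda$ depends on at most $d|Q_{\Lambda^{(r)}}|$ edges, the Cauchy--Schwarz inequality gives
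\[
p(1-p)(\partial_p\EE_pY_\Lambda)^2\leq d\,|Q_{\Lambda^{(r)}}|\Var_pY_\Lambda ,
\]
and hence the lower bound on $\sigma^2$ in \eqref{eq:phi}. The function $\log\theta(p)/\log p$ is nonincreasing \cite[Theorem 2.38]{Gr} and $0<\theta<1$, so $\theta'\geq\theta\log\theta/(p\log p)>0$.

By \eqref{eq:taylor} and the implicit function theorem, the set $\Re\psi(p,x+iy)<0$ is given near $0$ by $x>-\varphi(y)$, with $\varphi$ as in \eqref{eq:phi}. Thus $F(p,\cdot)$ continues $f(p,\cdot)$ to $\mathcal D_p$ if $\epsilon$ is small.

To estimate derivatives, let $|h|\leq\delta/2$ and $\Re\psi(p,h)\leq0$. The function $\psi$ is locally Lipschitz. For a small $c>0$, \eqref{eq:holes} and \eqref{eq:Zbound} therefore give $|G_X|\leq e^{-(\tau-2)|X|}$ on the disc of radius $c|X|^{-1/(d-1)}$ around $h$. Cauchy estimates yield
\[
\sum_{X\ni0}|\partial_h^kG_X|\leq k!\,c^{-k}\sum_{n\geq1}n^{k/(d-1)}e^{-n}\leq C^{k+1}(k!)^{d/(d-1)} .
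\]
On the rest of $\mathcal D_p$ the real part of $h$ is bounded below by a positive constant, and the bound is immediate from \eqref{eq:f}. \qed

\section{The natural boundary}
\label{s:nat}

We now show that the hypersurface $\Re\psi=0$ is made of complex curves, and that almost every point of each curve over $J$ is singular.

By \eqref{eq:taylor}, $\partial_h\psi(p,0)<0$ on $J$. Choose a convex open set $\mathcal U'\Subset\mathcal U$ containing $J$, such that $\partial_h\psi(p,0)\neq0$ and $|\arg(-\partial_h\psi(p,0))|\leq\pi/10$ on its closure. By the implicit function theorem there is $c_0>0$ such that, for $|c|<c_0$ and $p\in\mathcal U'$, the equation
\[
\psi(p,\lambda_c(p))=c
\]
has a unique small solution. It is smooth in $(p,c)$ and is $O(|c|)$.

Let $c\in i\RR$. By Proposition \ref{p:psi}, $d\psi$ is complex linear at every point of the graph of $\lambda_c$. Differentiating the equation in $\bar p$ shows that \emph{$\lambda_c$ is holomorphic in $\mathcal U'$}. Moreover $\psi(p,\lambda_c(p)+t)=c+t\,\partial_h\psi(p,\lambda_c(p))+O(|t|^2)$. If $c_0$ and $t_1$ are small, the real part of this is negative for $t$ in the sector
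\[
\Sigma:=\{0<|t|<t_1,\ |\arg t|<\pi/4\}.
\]
Hence
\[
g_c(p,t):=F(p,\lambda_c(p)+t)\ \text{ is bounded and holomorphic on }\mathcal U'\times\Sigma .
\]

\begin{prop}
\label{p:polar}
Let $c\in i\RR$, $|c|<c_0$. The set of $p\in J$ for which $g_c(p,\cdot)$ extends holomorphically to a neighbourhood of $t=0$ is a countable union of compact polar sets.
\end{prop}

We will use the two constants theorem \cite[\S4.3]{Ra} twice. If $\Omega\subset\CC$ is a bounded domain, $E,E'\subset\Omega$ are compact, and $E$ is not polar, then there is $\alpha\in(0,1)$ such that
\begin{equation}
\label{eq:two}
\sup_{E'}|u|\leq\big(\sup_E|u|\big)^\alpha\big(\sup_\Omega|u|\big)^{1-\alpha}
\end{equation}
for all bounded holomorphic functions $u$ on $\Omega$.

\subsection{The expansion at $p=1$}

Put $q=1-p$ and $z=e^{-h}$. Then
\begin{equation}
\label{eq:animals}
f=\sum_G(1-q)^{e(G)}q^{\ell(G)}z^{|G|},
\end{equation}
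where $G$ runs over the finite connected subgraphs of $\ZZ^d$ with least vertex $0$. Here $|G|$ and $e(G)$ count the vertices and edges of $G$, and $\ell(G)$ counts the edges which are not in $G$ but have an end point in $G$. Since $e+\ell\leq2d|G|$, comparison with percolation at $\tilde p$ gives
\[
\sum_{|G|=n}|1-q|^{e(G)}|q|^{\ell(G)}\leq(|1-q|+|q|)^{2dn},\qquad q\in\CC .
\]
So for each $\mu<1$ the series \eqref{eq:animals} is bounded and holomorphic for $|z|\leq\mu$ and small $|q|$. Writing it as $\sum_m\Pi_m(z)q^m$, we obtain
\begin{equation}
\label{eq:inside}
|\Pi_m(z)|\leq C_\mu^{m+1},\qquad|z|\leq\mu .
\end{equation}

The edge isoperimetric inequality gives $\ell(G)\geq2d|G|^{(d-1)/d}$, with equality for a cube with all its edges. Hence $\Pi_m$ is a polynomial. If $m=2dk^{d-1}$, only graphs with $|G|\leq k^d$ contribute to it, and those with $|G|=k^d$ which contribute have $\ell(G)=m$. Therefore
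\begin{equation}
\label{eq:degree}
\deg\Pi_m=k^d,\quad\text{and the leading coefficient of $\Pi_m$ is a positive integer.}
\end{equation}

\begin{lemm}
\label{l:cap}
There is no disc centred on the unit circle on which $|\Pi_m|\leq C^{m+1}$ for some $C$ and all $m$.
\end{lemm}

\begin{proof}
Suppose there is one. Let $m=2dk^{d-1}$, $n=k^d$, and $u(\zeta):=\zeta^n\Pi_m(1/\zeta)$. This is a polynomial, and $|u(0)|\geq1$ by \eqref{eq:degree}. Our disc contains points with $|z|>1$. Hence there are $\nu<1$ and a closed disc $E\subset\{|\zeta|\leq\nu\}$, independent of $k$, on which $|u|\leq\nu^nC^{m+1}$. By \eqref{eq:inside} and the maximum principle, $|u|\leq\mu^{-n}C_\mu^{m+1}$ on the unit disc. Applying \eqref{eq:two} in the unit disc with $E'=\{0\}$ gives
\[
1\leq\big(\nu^\alpha\mu^{\alpha-1}\big)^n\big(C^\alpha C_\mu^{1-\alpha}\big)^{m+1},
\]
where $\alpha$ depends on neither $k$ nor $\mu$. Fix $\mu$ so close to $1$ that $\nu^\alpha\mu^{\alpha-1}<1$. As $n/m=k/2d\to\infty$, we reach a contradiction.
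\end{proof}

\subsection{Proof of Proposition \ref{p:polar}}

Let $E_j$ be the set of $p\in J$ for which $g_c(p,\cdot)$ extends to $|t|<1/j$ and is bounded by $j$ there. By Montel's theorem $E_j$ is compact, and the set in the proposition is $\bigcup_jE_j$. Suppose that some $E_j$ is not polar.

For a small $t_0>0$ expand $g_c(p,t)=\sum_nu_n(p)(t-t_0)^n$. The coefficients are holomorphic in $\mathcal U'$. The disc $|t-t_0|\leq t_0/2$ lies in $\Sigma$, so Cauchy estimates give
\[
|u_n|\leq C(2/t_0)^n\ \text{ on }\mathcal U',\qquad|u_n|\leq j(2j)^n\ \text{ on }E_j .
\]
Let $E'\subset\mathcal U'$ be a closed disc centred at $p=1$. By \eqref{eq:two}, the series converges locally uniformly for
\[
p\in E',\qquad|t-t_0|<(2j)^{-\alpha}(t_0/2)^{1-\alpha},
\]
with $\alpha>0$ independent of $t_0$. For small $t_0$ this radius exceeds $2t_0$, and we fix such a $t_0$. Put $h_1:=\lambda_c(1)$. Returning to the variable $h=\lambda_c(p)+t$, we obtain a function $\widetilde F$ which is holomorphic near $\{1\}\times\{|h-h_1-t_0|\leq2t_0\}$ and equals $F$ near $(1,h_1+t_0)$.

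At $p=1$ we have $Z(\Lambda^{(r)})=e^{-h|Q_\Lambda|}$. Since $\Re\psi(1,h_1)=0$, \eqref{eq:limit} gives $\Re h_1=0$. Thus $\Re(h_1+t_0)>0$. By \eqref{eq:Ff}, $\widetilde F$ agrees with \eqref{eq:animals} near $(1,h_1+t_0)$, first for real $p\leq1$ and then for complex $p$. So the coefficient of $q^m$ in $\widetilde F$ is $\Pi_m(e^{-h})$ near $h_1+t_0$, and hence on the whole disc, in particular near $h_1$. Cauchy estimates in $q$ now give $|\Pi_m(z)|\leq C^{m+1}$ in a neighbourhood of the point $e^{-h_1}$ of the unit circle. This contradicts Lemma \ref{l:cap}. \qed

\subsection{Completion of the proof of the theorem}

Let $\mathcal E(p_1)$ be the union of the sets in Proposition \ref{p:polar} over $c\in i\mathbb Q$, $|c|<c_0$. It is polar. For $p\in(p_1,1)$ decrease $\epsilon$ so that every point of the curve $x=-\varphi(y)$, $|y|<\epsilon$, has the form $\lambda_c(p)$ with $c\in i\RR$, $|c|<c_0$. The points with $c\in i\mathbb Q$ are dense in the curve. If $p\notin\mathcal E(p_1)$, then $f(p,\cdot)$ extends across none of them. The points of the curve across which it extends form a relatively open set, so there are none.

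Finally, let $p_1$ run through a sequence decreasing to $p_c$, and let $\mathcal E$ be the union of the sets $\mathcal E(p_1)$. The statement about sectors follows because the curve is tangent to the imaginary axis at $0$. \qed

\vspace{0.4cm}
\begin{center}
{\sc Appendix: Good blocks, uniformly in $p$.}
\end{center}

Here we prove Lemma \ref{l:good}. The first condition in the definition of a good block holds if each of the $3^d$ blocks meets an infinite cluster. This event is increasing and its $\PP_{p'}$-probability tends to one. We are left with the second condition, which is not monotone in $p$.

For a fixed $p>p_c$ we use Contreras--Martineau--Tassion \cite[Proposition 1.3]{CMT}. With probability tending to one as $n\to\infty$, all vertices in the $\ell^1$ ball of radius $n/5$ which are connected to the complement of the ball of radius $n/2$ are connected to each other inside the latter ball. Taking $n=10dN$ gives the second condition, so $\EE_p\beta_0\to0$ for each $p>p_c$.

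By compactness it suffices to prove uniformity near each $p_0\in[p',1]$. Since $\EE_p\beta_0$ is a polynomial in $p$, there are a scale $N_0$ and a neighbourhood $I$ of $p_0$ in $[p',1]$ on which \eqref{eq:tail} holds for the blocks of scale $N_0$. In the rest of the proof, blocks are of that scale. With probability tending to one as $N\to\infty$, uniformly in $p\in I$, every bad component meeting $[-rN,rN]^d$ has fewer than $\sqrt N$ blocks. Assume that this holds.

Call a block inside this cube \emph{free} if it lies in none of the hulls of these components. Free blocks are good. The hulls are nested or disjoint. Away from the faces of the cube, the boundary of a maximal hull is therefore a connected set of free blocks. By making detours along these boundaries, we can join any two free blocks within distance $O(\sqrt N)$ of $[-N,2N]^d$ by a path of free blocks which also stays within distance $O(\sqrt N)$ of $[-N,2N]^d$. Consequently, all vertices in these blocks which are long at scale $N_0$ are connected to each other inside $[-rN,rN]^d$.

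A vertex of $[-N,2N)^d$ which is long at scale $N$ is also long at scale $N_0$. Its cluster is too large to fit in one of the hulls, so the vertex is joined to a free block by an open path of diameter $O(\sqrt N)$. Hence the second condition holds at scale $N$. \qed

\end{document}
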